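# Uniform $F$-regularity of KLT singularities in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $n$-dimensional KLT singularity of normalized volume at least $\varepsilon$ is strongly $F$-regular once the characteristic exceeds a constant depending only on $n$ and $\varepsilon$. Its $F$-signature is then comparable to its normalized volume, with constants depending only on $n$. We assume no bound on the multiplicity or the index, no lifting to characteristic zero and no resolution of singularities. The proof expresses log discrepancies through Moore determinants and uses them to construct a degeneration that is approximated by a bounded family.

## 1. Introduction

A local ring $R$ of characteristic $p>0$ is *strongly $F$-regular* when a positive proportion of its Frobenius pushforwards is free. This proportion is the *$F$-signature* $s(R)$ [AL03], [BST12]. Strongly $F$-regular pairs are Kawamata log terminal (KLT) [HW02]. Conversely, a fixed complex KLT pair has strongly $F$-regular reductions for all large $p$ [Har98b], [MS97], [Tak04]. The bound on $p$ depends on the pair, so this converse says nothing about a singularity that is given in characteristic $p$. Patakfalvi, Schwede and Tucker asked whether the bound can be made uniform.

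**Question 1.1** ([PST17, Question 4.32])**.** In a fixed dimension, are all KLT singularities of sufficiently large characteristic strongly $F$-regular?

The answer is yes for surfaces [Har98a] and no for threefolds [CTW18]. Several positive results survive in low dimension. KLT threefolds are Cohen–Macaulay in large characteristic [HaWi19], and $\varepsilon$-KLT log del Pezzo surfaces are globally $F$-regular when $p$ is large in terms of $\varepsilon$ [CTW17]. See [Jia26] for threefolds of Fano type. Liu and Pande [LP26] proved that threefold KLT singularities which are not weakly exceptional are $F$-regular for $p>5$. These results use birational geometry that is not known in higher dimension.

We show that in every dimension, Question 1.1 can fail only along sequences whose normalized volume $\widehat{\mathrm{vol}}$ [Li18] tends to zero.

**Theorem 1.2.** *For every $n\ge2$ and $\varepsilon>0$ there is a number $p_0=p_0(n,\varepsilon)$ with the following property. Let $o\in(X,\Delta)$ be a closed point of an $n$-dimensional KLT pair over an algebraically closed field of characteristic $p>p_0$. Assume that $\widehat{\mathrm{vol}}(o,X,\Delta)\ge\varepsilon$ and that the nonzero coefficients of $\Delta$ are at least $\varepsilon$. Then $(X,\Delta)$ is strongly $F$-regular at $o$, and*
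$$\frac{\widehat{\mathrm{vol}}(o,X,\Delta)}{n!\,(48n(n+1))^n}\ \le\ s(\mathcal O_{X,o},\Delta)\ \le\ \frac{\widehat{\mathrm{vol}}(o,X,\Delta)}{n!}.$$

The upper bound is elementary and holds in every characteristic; compare [LLX20, §6]. Neither of the two hypotheses involving $\varepsilon$ can be dropped (Remark 6.2). Our proof does not make $p_0$ effective.

### 1.1. Boundedness

Over $\mathbb C$, Xu and Zhuang [XZ24] proved that singularities of normalized volume at least $\varepsilon$ are bounded up to special degeneration. Their proof uses the minimal model program and vanishing theorems. In our setting it is not known in advance that the singularities are Cohen–Macaulay, or that they have bounded multiplicity. Both facts follow from the theorem.

**Corollary 1.3.** *In Theorem 1.2, put $R=\mathcal O_{X,o}$ and $C=n!\,(48n(n+1))^n/\varepsilon$. Then:*

1. *$R$ is Cohen–Macaulay and pseudo-rational.*
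2. *$R$ has multiplicity at most $n!\,C^{n-1}$ and embedding dimension at most $n!\,C^{n-1}+n-1$.*
3. *Every $\mathbb Q$-Cartier Weil divisor has index at most $C$ at $o$, and the local étale fundamental group has order at most $C$.*

### 1.2. Reduction modulo $p$

Carvajal-Rojas, Schwede and Tucker [CRST18] asked whether the $F$-signatures of the reductions of one complex KLT singularity stay away from zero. Liu and Pande [LP26] settled several cases and asked for a lower bound linear in the normalized volume. Positivity was then proved by Ajit–Apsley [AA26] and Luo–Polstra [LuoP26]. Trung–Truong [TT26] proved the linear bound, with a better constant than ours.

Those theorems start from a singularity over $\mathbb C$, whose reductions are already known to be $F$-regular. Theorem 1.2 recovers positivity and a linear bound (Remark 6.3). It also applies to singularities that vary with $p$ and need not lift.

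### 1.3. Proof strategies

Liu and Pande degenerate a singularity to the cone over a Kollár component and lift Frobenius splittings from the cone. We also lift splittings from an associated graded ring, but we have to find the valuation without the minimal model program.

In Section 3 we express the log discrepancy by inequalities for Moore determinants. These inequalities make sense for filtrations, and they survive specialization. A filtration satisfying them is dominated by a valuation satisfying them. This replaces inversion of adjunction.

In Section 4 we choose a valuation $v$ by a variational argument in the style of Ekeland [Eke74]. Its graded ring $S$ satisfies an Izumi inequality at a general point, with constant $n$. This plays the role of the estimates in [Zhu24] and [XZ24].

In Section 5 we use the Frobenius trace, in the spirit of [MuSc14], to show that elements of bounded degree generate almost all of $S$. They define a member of a bounded family, to which Hara's theorem applies. Section 6 lifts the resulting splittings. We never need $S$ to be normal or finitely generated.

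## 2. Preliminaries

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $q,q',q_1,q_2$ denote powers of $p$. We let $X=\operatorname{Spec}B$ be a normal variety of dimension $n$ with function field $K$. The closed point $o$ has ideal $\mathfrak m$, and $R=B_{\mathfrak m}$.

The $\mathbb Q$-divisor $\Delta$ is effective and $(X,\Delta)$ is KLT. This means that $K_X+\Delta$ is $\mathbb Q$-Cartier and every divisor $E$ over $X$ has log discrepancy $A(E)>0$. After shrinking $X$, we fix $r\ge1$ and a rational $r$-canonical form $\omega$ with $\operatorname{div}\omega=-r\Delta$. We write $\mathbf 1=(1,\dots,1)\in\mathbb Z^n$.

### 2.1. Valuations and normalized volume

Valuations are trivial on $k$, and real unless stated otherwise. A valuation of any rank on a function field is *Abhyankar* if its rational rank and residual transcendence degree add up to the transcendence degree of the field. Its value group and residue field are then finitely generated, and its restrictions to subfields are Abhyankar. The Abhyankar valuations with value group isomorphic to $\mathbb Z$ are the divisorial ones.

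Let $\mathrm{Val}(B)$ be the set of valuations of $K$ centered at $o$. For $v\in\mathrm{Val}(B)$ put $\mathfrak a_\lambda(v)=\{f\in B: v(f)\ge\lambda\}$. By [Cut14],
$$\mathrm{vol}(v):=\lim_{\lambda\to\infty}\frac{n!\dim B/\mathfrak a_\lambda(v)}{\lambda^n}=\lim_{\lambda\to\infty}\frac{\operatorname{mult}\mathfrak a_\lambda(v)}{\lambda^n}.$$
The *normalized volume* $\widehat{\mathrm{vol}}=\widehat{\mathrm{vol}}(o,X,\Delta)$ is the infimum of $A(E)^n\,\mathrm{vol}(\operatorname{ord}_E)$ over divisors $E$ with center $o$. We assume from now on that $\widehat{\mathrm{vol}}\ge\varepsilon$, where $0<\varepsilon\le1$.

**Lemma 2.1.** *Let $k'\supset k$ be algebraically closed. Every divisor $E$ over $X_{k'}$ with center $o$ satisfies $A(E)>0$ and $A(E)^n\,\mathrm{vol}(\operatorname{ord}_E)\ge\widehat{\mathrm{vol}}$.*

*Proof.* Spread out $E$ and $\mathfrak a=\mathfrak a_\lambda(\operatorname{ord}_E)$ over a finitely generated $k$-subalgebra of $k'$. A general closed fibre gives a divisor over $X$ with center $o$ and the same log discrepancy. It also gives an ideal of the same multiplicity as $\mathfrak a$, vanishing to order at least $\lambda$ along that divisor. Thus $A(E)>0$ and $A(E)^n\operatorname{mult}(\mathfrak a)/\lambda^n\ge\widehat{\mathrm{vol}}$. Let $\lambda\to\infty$. ∎

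### 2.2. $F$-signature and the Frobenius trace

For $q=p^e$, let $I_q\subset R$ consist of the elements sent into $\mathfrak mR$ by every $R$-linear map $F^e_*R(\lceil(q-1)\Delta\rceil)\to R$. The limit
$$s(R,\Delta)=\lim_{q\to\infty} q^{-n}\dim R/I_q$$
exists, and it is positive exactly when $(R,\Delta)$ is strongly $F$-regular [BST12]. It is unchanged by algebraically closed extensions of $k$. By Lemma 2.1, we may therefore enlarge $k$ when proving the lower bound in Theorem 1.2.

A *$p$-basis* $z=(z_1,\dots,z_n)$ is a separating transcendence basis of $K/k$. Put $dz=dz_1\wedge\dots\wedge dz_n$ and
$$J_z=(dz)^r/\omega,\qquad\text{so that}\qquad \tfrac1r\operatorname{div}J_z=\operatorname{div}(dz)+\Delta .$$
If all $z_i$ lie in $B$, then $\operatorname{div}(dz)\ge0$ and $J_z\in B$.

Each $u\in K$ is uniquely $\sum u_\alpha^qz^\alpha$ with $\alpha\in[0,q)^n$. Set $\Phi_{z,q}(u)=u_{(q-1)\mathbf 1}$. The map $u\,dz\mapsto\Phi_{z,q}(u)\,dz$ is the trace of Frobenius and does not depend on $z$. Equivalently,
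$$\Phi_{z,q}(u)=\Phi_{z',q}(j^{1-q}u)\quad\text{if } dz=j\,dz'. \tag{2.1}$$
Take $z'$ to be local coordinates at a point of codimension one. For every Weil divisor $F$ we obtain
$$\operatorname{div}u\ge(q-1)\operatorname{div}(dz)+qF\ \Longrightarrow\ \operatorname{div}\Phi_{z,q}(u)\ge F. \tag{2.2}$$

Let $\partial^{[\alpha]}=\partial_z^{[\alpha]}$ be the Hasse derivatives. They satisfy
$$\begin{gathered}\Phi_{z,q}(u)^q=\partial^{[(q-1)\mathbf 1]}u,\qquad(\partial^{[\alpha]}u)^q=\partial^{[q\alpha]}(u^q),\\ \Phi_{z,q}(u\,\partial^{[\alpha]}u')=(-1)^{|\alpha|}\Phi_{z,q}(u'\,\partial^{[\alpha]}u)\quad\text{for }\alpha\in[0,q)^n.\end{gathered}\tag{2.3}$$
The last identity is checked on monomials, using $\binom{a-1-i}{a}=(-1)^a\binom ia$.

We fix a separable Noether normalization $k[\xi]\subset B$ with all $\xi_i\in\mathfrak m$, and put
$$J=J_\xi,\qquad \psi_q(u)=\Phi_{\xi,q}(J^{\lceil q/r\rceil}u).$$
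By (2.2), $\operatorname{div}u\ge qF$ implies $\operatorname{div}\psi_q(u)\ge F$. In particular $\psi_q(B)\subset B$. No uniform constant below will depend on $r$, $\xi$ or $J$.

The following use of the implicit function theorem also appears in [LuoP26]; compare [AA26].

**Lemma 2.2.** *Let $x$ be a $p$-basis contained in $B$, and let $0\ne g\in B$ satisfy $\operatorname{div}g\ge\operatorname{div}(dx)$. Then $g^{2|\alpha|}\partial_x^{[\alpha]}$ preserves $B$, and $\partial_x^{[\alpha]}(g^iB)\subset g^{i-3|\alpha|}B$ for $i\ge0$. The same holds for $R$.*

*Proof.* By normality we may work in the local ring $O$ of a prime divisor. Choose local coordinates $\zeta$, let $M$ be the Jacobian matrix of $x$, and put $j=\det M$. The equation $x(\zeta+jU)=x(\zeta)+j^2T$ can be rewritten as
$$U+(\text{terms of degree}\ge2\text{ in }U)=\operatorname{adj}(M)T,$$
with coefficients in $O$. It therefore has a solution $U$ over $O[[T]]$. Hence $f\mapsto\sum j^{2|\alpha|}\partial_x^{[\alpha]}f\cdot T^\alpha$ is a ring homomorphism $O\to O[[T]]$. The coefficient of $T^\alpha$ in the image of $g^if$ lies in $g^{i-|\alpha|}O$. Since $j$ divides $g$, both claims follow. ∎

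### 2.3. Semigroups

We use the following form of Khovanskii's theorem.

**Theorem 2.3** ([KaKh12, §1])**.** *Let $\Gamma$ be a semigroup generating $\mathbb Z^d$, and let $\mathcal C$ be the closed convex cone that it spans.*

1. *If a closed cone lies in $\operatorname{int}\mathcal C\cup\{0\}$, then all but finitely many of its lattice points belong to $\Gamma$.*
2. *If a linear form $\ell$ is positive on $\Gamma\setminus\{0\}$, then $\lambda^{-d}\#\{u\in\Gamma:\ell(u)\le\lambda\}$ tends to the volume of $\mathcal C\cap\{\ell\le1\}$, which may be infinite.*

## 3. Log discrepancies and Moore determinants

In this section we extend the log discrepancy to all valuations and to filtrations. For other extensions to valuations in positive characteristic, see [Tem16] and [Can20].

### 3.1. Admissible filtrations

Put $Q=q^n$ and $N=N_q=Q(q-1)/2$, and define $Q',N'$ from $q'$ in the same way. For a tuple $f=(f_1,\dots,f_Q)$ in $K$, write $f_i=\sum c_{i\alpha}^qz^\alpha$. Its *Moore determinant* is
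$$W_z(f)=\det(c_{i\alpha}^q)=\det\big(\partial_z^{[\alpha]}f_i\big)_{i,\ \alpha\in[0,q)^n}.$$
The two determinants agree because the matrix $(\partial^{[\alpha]}z^\beta)$ is unitriangular. Note that $W_z$ is $K^q$-multilinear. Set
$$G_q(f)=J_z^N\,W_z(f)^r.$$
For tuples $f,f'$ of levels $q,q'$, let $f\star f'=(f_i^{q'}f'_j)_{i,j}$. This is a tuple of level $qq'$.

**Lemma 3.1.**

1. *The form $W_z(f)(dz)^N$, and hence $G_q(f)$, is independent of $z$.*
2. *If $f^1,\dots,f^r$ are tuples in $B$, then $J_z^NW_z(f^1)\cdots W_z(f^r)\in B$.*
3. *$G_{qq'}(f\star f')=\pm G_q(f)^{q'Q'}G_{q'}(f')^{Q}$ and $N_{qq'}=q'Q'N+QN'$.*

*Proof.* (1) We have $K\otimes_{K^q}K=K[\delta]/(\delta_1^q,\dots,\delta_n^q)$, where $\delta_i=1\otimes z_i-z_i\otimes1$. In this ring $1\otimes f=\sum\partial^{[\alpha]}f\cdot\delta^\alpha$. A change of $z$ acts on the basis $(\delta^\alpha)$ by a block triangular matrix. Its determinant is that of the Jacobian matrix acting linearly on the truncated polynomial ring. This is a character of $\mathrm{GL}_n$ of degree $\sum|\alpha|=nN$, so it is $\det^N$.

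(2) By (1), each $W_z(f^j)(dz)^N$ is regular on the smooth locus of $X$. Divide their product by $\omega^N$, and use $\Delta\ge0$ and normality.

(3) The formula for determinants in the tower $K^{qq'}\subset K^{q'}\subset K$ gives $W_z(f\star f')=\pm W_z(f)^{q'Q'}W_z(f')^Q$. Here we use that the norm from $K^{q'}$ to $K^{qq'}$ is the $Q$-th power. The identity for $N_{qq'}$ is immediate. ∎

**Definition 3.2.** A *filtration* is a function $\beta:B\to[0,\infty]$ with $\beta(0)=\infty$, $\beta(f+f')\ge\min(\beta(f),\beta(f'))$ and $\beta(ff')\ge\beta(f)+\beta(f')$. It is *$a$-admissible* if
$$\tfrac1r\beta(G_q(f))+aN\ \ge\ \sum_i\beta(f_i) \tag{3.1}$$
for all $q$ and all tuples $f$ in $B$. For $w\in\mathrm{Val}(B)$, let $a(w)$ be the least such $a$, or $\infty$ if there is none.

For a valuation, (3.1) is unaffected by multiplying the $f_i$ by $q$-th powers, so it holds for all tuples in $K$. Taking $f=(z^\alpha)$ gives
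$$a(w)\ \ge\ \langle z\rangle_w:=\sum_iw(z_i)-\tfrac1rw(J_z).$$
We call $z$ *$\eta$-orthogonal* for $w$ if
$$w\Big(\sum_{\alpha\in[0,p)^n}c_\alpha^pz^\alpha\Big)\le\min_\alpha w(c_\alpha^pz^\alpha)+\eta\qquad\text{for all }c_\alpha\in K.$$
By iteration, the same inequality then holds at level $q$ with error $\eta q$.

**Lemma 3.3.** *Let $w\in\mathrm{Val}(B)$.*

1. *If $z$ is $0$-orthogonal, then $a(w)=\langle z\rangle_w$. In particular $a(\operatorname{ord}_E)=A(E)$.*
2. *If $z$ is $\eta$-orthogonal, then $w(z^\alpha\partial_z^{[\alpha]}f)\ge w(f)-p\eta|\alpha|$ for all $f$ and $\alpha$.*
3. *If $a(w)<\infty$, then every $p$-basis is $\eta$-orthogonal for some $\eta$. Moreover, for every $\eta>0$ there is an $\eta$-orthogonal $p$-basis.*

*Proof.* (1) The $i$-th row of $(c_{i\alpha}^qz^\alpha)$ has entries of value at least $w(f_i)$. Its determinant has value $w(W_z(f))+N\sum w(z_i)$. This gives (3.1) with $a=\langle z\rangle_w$. For $\operatorname{ord}_E$, use a uniformizer together with lifts of a $p$-basis of $k(E)$.

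(2) For $\alpha\ne0$ choose $q$ with $\max\alpha_i<q\le p|\alpha|$. The operator $z^\alpha\partial^{[\alpha]}$ is $K^q$-linear and multiplies each $z^\beta$ by an integer.

(3) Let $f=\sum c_\alpha^pz^\alpha$. Apply (3.1) at level $p$ to the monomial tuple with $z^\alpha$ replaced by $f$. This gives $w(f)\le w(c_\alpha^pz^\alpha)+N_p(a(w)-\langle z\rangle_w)$, which is the first claim. In particular, all $K^p$-subspaces of $K$ are closed for $w$.

Let $K^p\subset K_0\subsetneq K$ be a field. Since $K_0$ is closed, there is $z\notin K_0$ with $w(z-c)\le w(z)+\eta$ for all $c\in K_0$. By density this also holds for $c$ in the henselization $K_0^h$.

Let $\theta$ be a root of a polynomial of degree less than $p$ over $K_0$. Since $z$ is purely inseparable over $K_0$, all conjugates of $\theta$ over $K_0^h$ are equally distant from $z$. Their mean $c$ lies in $K_0^h$, so $w(z-\theta)\le w(z-c)\le w(z)+\eta$. It follows that $w(z-\theta)\le\min(w(z),w(\theta))+\eta$. Multiplying over the roots and using Gauss's lemma, we get
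$$w\Big(\sum_{i<p}c_iz^i\Big)\le\min_iw(c_iz^i)+(p-1)\eta\qquad(c_i\in K_0).$$
Start from $K_0=K^p$ and adjoin $n$ such elements in turn. The resulting $p$-basis is $n(p-1)\eta$-orthogonal. ∎

We will also extend scalars. Let $\Omega\supset k$ be a field with a real valuation $\mathrm{val}$. Every finite-dimensional $k$-subspace of $K$ has a basis $(e_i)$ whose initial forms for $w$ are linearly independent. The *Gauss extension* of $w$ to $K\otimes_k\Omega$ is
$$w_\Omega\Big(\sum e_i\otimes c_i\Big)=\min_i\big(w(e_i)+\mathrm{val}(c_i)\big).$$
It is a valuation, because $\operatorname{gr}_wK\otimes_k\operatorname{gr}\Omega$ is a domain. Extend $W_\xi$ multilinearly over $\Omega$. Expanding in the $e_i$ gives
$$w_\Omega(W_\xi(F))+N\big(\tfrac1rw(J)+a(w)\big)\ \ge\ \sum_iw_\Omega(F_i). \tag{3.2}$$
In particular, for a trivially valued algebraically closed field $k'$, the valuation $w_{k'}$ has the same volume and the same value of $a$ as $w$.

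### 3.2. Approximation by divisors

**Proposition 3.4.** *Let $k'\supset k$ be algebraically closed, and let $w\in\mathrm{Val}(B_{k'})$ have $a(w)<\infty$. Then $a(w)>0$ and $a(w)^n\,\mathrm{vol}(w)\ge\widehat{\mathrm{vol}}$.*

*Proof.* By Lemma 2.1 we may assume $k'=k$. Fix $\lambda>0$ and a small rational $\eta>0$, and put $\rho=2p\eta$. Choose an $\eta$-orthogonal $p$-basis $z$. After multiplying by $p$-th powers, we may assume $w(z_i)>0$. Choose a primitive element $y$ of $K/k(z)$ that is integral over $k[z]$ and has $w(y)>0$. Let $P(z,Y)$ be its minimal polynomial.

Let $\mathcal F\subset K^*$ be a finite set containing the $z_i$, the element $J_z$, generators of $\mathfrak a_\lambda(w)$, and algebra generators of $B$ lying in $\mathfrak m$. Write each element of $\mathcal F$ as a ratio of polynomials in $z,y$. Let $\mathcal P\subset k[z,Y]$ consist of these polynomials and $\partial P/\partial Y$. Fix $C>1+\max_{h\in\mathcal P}w(h(z,y))$.

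Extend $w$ to $K[T_1,\dots,T_n]$ by the Gauss rule with $w(T_i)=\rho$. By Lemma 3.3(2), the Taylor series $\sum z^\alpha\partial_z^{[\alpha]}f\cdot T^\alpha$ converges and has value $w(f)$. This ring homomorphism sends $z_i$ to $z_i'=z_i(1+T_i)$. A sufficiently long truncation $Y_0\in K[T]$ of the series of $y$ therefore satisfies
$$w(Y_0)>0,\qquad w(P(z',Y_0))>2C,\qquad w(h(z',Y_0))=w(h(z,y))\quad(h\in\mathcal P).$$

These conditions involve the values of finitely many elements of $K$. Divisorial valuations with rational values are dense among all valuations [BJ22, §2]. So there is such a valuation $w'$ with $w'(z_i)>0$ whose Gauss extension satisfies the two inequalities, and satisfies the equalities up to an error $\eta$.

By Hensel's lemma, $P(z',Y)$ has a root $Y_1$ in the $w'$-completion of $K(T)$ with $w'(Y_1-Y_0)>C$. Embed $K$ in this completion by $z\mapsto z'$ and $y\mapsto Y_1$, and let $u$ be the induced valuation on $K$. Then $|u-w|\le2\eta$ on $\mathcal F$. We may make the error smaller still, so that $u$ is positive on the chosen generators of $B$. Thus $u\in\mathrm{Val}(B)$. It is divisorial, being a nontrivial restriction of a divisorial valuation of $K(T,Y_1)$.

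The derivation $(1+T_i)\partial/\partial T_i$ lowers values by at most $\rho$. It restricts to $z_i\partial/\partial z_i$ on the embedded copy of $K$. If $\zeta$ is a $0$-orthogonal $p$-basis for $u$, it follows that
$$a(u)=\langle\zeta\rangle_u=\langle z\rangle_u-u\Big(\det\Big(\frac{z_i}{\zeta_j}\frac{\partial\zeta_j}{\partial z_i}\Big)\Big)\le\langle z\rangle_u+n\rho\le a(w)+O(\eta).$$
Also $\mathrm{vol}(u)\le\operatorname{mult}\mathfrak a_\lambda(w)/(\lambda-2\eta)^n$. We know that $a(u)>0$ and $a(u)^n\,\mathrm{vol}(u)\ge\widehat{\mathrm{vol}}>0$. Let $\eta\to0$ and then $\lambda\to\infty$. ∎

### 3.3. From filtrations to valuations

The next proof adapts Berkovich's proof that the spectrum of a Banach ring is nonempty [Ber90, §1.2].

**Proposition 3.5.** *Let $\beta$ be an $a$-admissible filtration that is positive on $\mathfrak m$. Suppose that $\beta(J^m)=O(m)$. Then there is $w\in\mathrm{Val}(B)$ with $w\ge\beta$ and $a(w)\le a$.*

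*Proof.* Call a filtration $\sigma$ *homogeneous* if $\sigma(f^m)=m\sigma(f)$. Call $h$ *multiplicative* for $\sigma$ if $\sigma(hf)=\sigma(h)+\sigma(f)$ for all $f$. We use two standard constructions [BGR84, §1.3.2].

First, $\hat\beta(f)=\lim\beta(f^m)/m$ is a homogeneous filtration with $\hat\beta\ge\beta$. Second, let $\sigma$ be homogeneous and $\sigma(h)<\infty$. Then
$$\sigma_h(f)=\lim_{m\to\infty}\big(\sigma(h^mf)-m\sigma(h)\big)$$
is a homogeneous filtration with $\sigma_h\ge\sigma$, for which $h$ is multiplicative of value $\sigma(h)$. Multiplicative elements for $\sigma$ remain multiplicative for $\sigma_h$, with the same values.

Put $C=(a+\hat\beta(J)/r)/2$. Let $\mathcal S$ be the set of homogeneous filtrations $\sigma\ge\beta$ for which $J$ is multiplicative of value $\hat\beta(J)$, and which satisfy
$$\tfrac1r\sigma(G_q(f))+aN+CQ\ \ge\ \sum_i\sigma(f_i)\qquad\text{for all }q,f. \tag{3.3}$$

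We claim that $\hat\beta_J\in\mathcal S$. Apply (3.1) for $\beta$ at level $qq'$ to $f\star(\xi^\alpha)$, and use Lemma 3.1(3). Dividing by $q'Q'$ and letting $q'\to\infty$ gives
$$\tfrac1r\hat\beta_J(G_q(f))+aN+CQ\ge\sum_i\hat\beta(f_i).$$
Now use the identity $G_q(h^{qm}f)=h^{rqmQ}G_q(f)$ with $h=J$, and let $m\to\infty$. This proves the claim.

The same identity shows that $\mathcal S$ is stable under $\sigma\mapsto\sigma_h$. It is also stable under suprema of chains. Let $w$ be a maximal element. Then $w_h=w$ whenever $w(h)<\infty$, so every element is multiplicative for $w$.

The prime ideal $\mathfrak p=\{w=\infty\}$ does not contain $J$. Suppose it is nonzero. Choose a nonzero $f\in\mathfrak p\cap k[\xi]$ of least degree, and write $f=\sum c_\alpha^p\xi^\alpha$. Apply (3.3) to the monomial tuple with $\xi^\alpha$ replaced by $f$. This shows that every $c_\alpha$ lies in $\mathfrak p$, contradicting minimality. Thus $w\in\mathrm{Val}(B)$.

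It remains to remove the term $CQ$. For $G_q(f)\ne0$, put $d_q(f)=\sum w(f_i)-w(G_q(f))/r-aN$. By Lemma 3.1(3), $d_{q^m}(f^{\star m})=d_q(f)N_{q^m}/N_q$. The left side is at most $Cq^{mn}$, while $N_{q^m}/q^{mn}\to\infty$. Hence $d_q(f)\le0$. ∎

## 4. An extremal valuation

In this section we choose the valuation along which we degenerate. The characteristic is still arbitrary.

### 4.1. Construction

**Lemma 4.1.** *If $w\ge v$ in $\mathrm{Val}(B)$ and $0\ne f\in\mathfrak m$, then $w(f)\,\mathrm{vol}(w)\le v(f)\,\mathrm{vol}(v)$.*

*Proof.* Put $H_v(\lambda)=\dim B/\mathfrak a_\lambda(v)$. For $h=f^m$, the colength of $(h)+\mathfrak a_\lambda(v)$ is $H_v(\lambda)-H_v(\lambda-v(h))$. The same holds for $w$. Since $\mathfrak a_\lambda(v)\subset\mathfrak a_\lambda(w)$, we get
$$H_w(\lambda)\le\sum_{j\ge0}\big[H_v(\lambda-jw(h))-H_v(\lambda-jw(h)-v(h))\big].$$
Put $\lambda=m\Lambda$ and let $m\to\infty$. This gives $\mathrm{vol}(w)\Lambda^n\le\mathrm{vol}(v)\frac{v(f)}{w(f)}\Lambda^n+O(\Lambda^{n-1})$. Let $\Lambda\to\infty$. ∎

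**Proposition 4.2.** *After enlarging $k$, there is $v\in\mathrm{Val}(B)$ with the following properties.*

1. *$0<a(v)\le2n+2$ and $\mathrm{vol}(v)\ge\widehat{\mathrm{vol}}/(2n+2)^n$.*
2. *Let $k'\supset k$ be algebraically closed, and let $w\in\mathrm{Val}(B_{k'})$ satisfy $w\ge v_{k'}$ and $a(w)<\infty$. Then $w\le \exp(a(w)-a(v))\cdot v_{k'}$ on $B_{k'}$.*

*Proof.* Consider all valuations $w$ with $a(w)<\infty$, over all algebraically closed extensions of $k$. We compare them using Gauss extensions. Put $\mathcal E(w)=a(w)+\log\mathrm{vol}(w)$. By Proposition 3.4,
$$\mathcal E(w)\ge a(w)-n\log a(w)+\log\varepsilon .$$
So $\mathcal E$ is bounded below. On each sublevel set of $\mathcal E$, the function $a$ is bounded above and the volume is bounded away from zero.

Choose $v_0$ with $\mathcal E(v_0)\le\inf\mathcal E+1$. Inductively choose $v_{i+1}\ge v_i$, over a possibly larger field, with
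$$\mathcal E(v_{i+1})\le\min\Big\{\mathcal E(v_i),\ \inf_{w\ge v_i}\mathcal E(w)+2^{-i}\Big\}.$$
Replace $k$ by the union of these fields, and put $v=\sup v_i$. By Lemma 4.1 this supremum is finite on nonzero elements, so $v$ is a valuation.

Passing to the limit in (3.1) gives $a(v)\le\liminf a(v_i)$. Also $\mathrm{vol}(v)\le\mathrm{vol}(v_i)$. Hence $\mathcal E(v)\le\lim\mathcal E(v_i)\le\mathcal E(w)$ for every $w\ge v$. Together with Lemma 4.1, this proves (2).

Finally, put $a=a(v)$. The inequality $\mathcal E(v)\le\mathcal E(\frac nav)+1$ gives $a\le n+1+n\log(a/n)\le n+1+a/2$. This and Proposition 3.4 prove (1). ∎

We fix this $v$ for the rest of the paper. Put
$$S=\operatorname{gr}_vB,\qquad S^\circ=\operatorname{gr}_vK,\qquad L=\operatorname{Frac}S.$$
We write $\bar f\in S^\circ$ for the initial form of $f\in K^*$. The degree of an inhomogeneous element is the largest degree of a component. We write $S_{\le\lambda}$ for the space of elements of degree at most $\lambda$.

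### 4.2. An Izumi inequality at a general point

Extend $v$ to an algebraic closure $\Omega$ of $K$. Let $O$ be its valuation ring and $\kappa$ its residue field. Since $O^*$ is divisible, there is a homomorphism $\lambda\mapsto t^\lambda$ from the value group to $\Omega^*$ with $v(t^\lambda)=\lambda$.

Sending $\bar f$ to the residue of $ft^{-v(f)}$ defines a homomorphism from $S_\kappa=S\otimes_k\kappa$ onto $\kappa$. Let $\mathfrak n$ be its kernel. No nonzero homogeneous element of $S$ lies in $\mathfrak n$.

**Proposition 4.3.** *If $0\ne\varphi\in\mathfrak n^j$, then $j\le n\deg\varphi$.*

*Proof.* Assume $j\ge1$ and put $\lambda=\deg\varphi>0$. Multiplication $y:B\otimes_k\Omega\to\Omega$ defines a smooth point of $X_\Omega$. At this point $J\ne0$, and the $\xi_i$ are étale coordinates. Let $v_\Omega$ be the Gauss extension of $v$.

For $\tau>0$ and $F\in B\otimes\Omega$, put
$$\chi(F)=\sup\Big\{\min_i\big(v_\Omega(F_i)+\tau\operatorname{ord}_yF_i\big)\ :\ F=\sum_iF_i\Big\},$$
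where the sums are finite. Define a filtration $\beta\ge v_\kappa$ on $B_\kappa$ by
$$\beta(f)=\sup\{\chi(F):F\in B\otimes O\text{ reduces to }f\}.$$

*Step 1: $\beta$ is $(a(v)+n\tau)$-admissible.* The formula for $W_\xi$ in terms of derivatives gives $\operatorname{ord}_yW_\xi(F)\ge\sum\operatorname{ord}_yF_i-nN$. Decompose each entry of a tuple $F$ as in the definition of $\chi$, and expand $G_q(F)=J^NW_\xi(F)^r$ multilinearly. By Lemma 3.1(2), every term lies in $B\otimes\Omega$. Apply (3.2) and the inequality for $\operatorname{ord}_y$ to each term. This yields
$$\tfrac1r\chi(G_q(F))+(a(v)+n\tau)N\ge\sum_i\chi(F_i).$$
By Lemma 3.1(2) again, $G_q$ preserves $B\otimes O$ and commutes with reduction. The claim follows.

*Step 2: $\beta(J^m)=O(m)$.* By Lemma 3.3 there is $C\ge0$ with $v(\partial_\xi^{[\alpha]}f)\ge v(f)-C|\alpha|$ for all $f\in K$ and all $\alpha$. The function
$$\chi'(F)=\min_\alpha\big(v(y(\partial_\xi^{[\alpha]}F))+(C+\tau)|\alpha|\big)$$
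is ultrametric and satisfies $\chi'(FF')\ge\chi'(F)+\chi'(F')$. Also $\chi'\ge v_\Omega+\tau\operatorname{ord}_y$, so $\chi'\ge\chi$.

Let $F\in B\otimes O$ reduce to $J^m$. By Cayley–Hamilton, $F$ divides its norm $\operatorname{Nm}F\in O[\xi]$ in $B\otimes O$. This norm reduces to $(\operatorname{Nm}J)^m\neq0$. Since $y(\xi_i)$ lies in the maximal ideal of $O$, some Taylor coefficient of $\operatorname{Nm}F$ at $y(\xi)$ of order at most $m\deg\operatorname{Nm}J$ is a unit. Therefore
$$\chi(F)\le\chi'(\operatorname{Nm}F)\le(C+\tau)\,m\deg\operatorname{Nm}J.$$

*Step 3: conclusion.* The ring $\{v_\Omega\ge0\}/\{v_\Omega>0\}$ is identified with $S_\kappa$ by $f\otimes t^{-v(f)}\mapsto\bar f$. Under this identification, $y$ induces the point $\mathfrak n$. Every element of $\mathfrak n$ lifts to $\ker y$: take any lift and subtract its value at $y$. Hence $\varphi$ has a lift $F$ with $\operatorname{ord}_yF\ge j$.

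Write $\varphi=\sum\bar f_i\otimes c_i$, with the $\bar f_i$ linearly independent and $v(f_i)\le\lambda$. Lift $c_i$ to $\tilde c_i\in O$, and put $F_0=\sum f_i\otimes\tilde c_it^{-v(f_i)}$. Then $v_\Omega(F-F_0)>0$, so $\chi(F_0)\ge\tau j$ for all small $\tau$.

The element $t^\lambda F_0$ lies in $B\otimes O$. It reduces to an element $f\in B_\kappa$ with $v_\kappa(f)=\lambda$ and $\beta(f)\ge\lambda+\tau j$. Proposition 3.5 gives a valuation $w\ge\beta$ with $a(w)\le a(v)+n\tau$. By Proposition 4.2(2), $\lambda+\tau j\le \exp(n\tau)\lambda$. Let $\tau\to0$. ∎

**Corollary 4.4.** *The valuation $v$ is Abhyankar, and $\dim S_{\le\lambda}\le(n\lambda+1)^n$.*

*Proof.* Let $d=\operatorname{trdeg}_kL$. This is the sum of the rational rank and the residual transcendence degree of $v$, so $d\le n$. The subalgebra generated by $S_{\le\lambda}$ has dimension at most $d$. Its singular locus is defined by a nonzero homogeneous ideal, so $\mathfrak n$ gives a smooth point. By Proposition 4.3, $S_{\le\lambda}\otimes\kappa$ injects into the jets of order $\lfloor n\lambda\rfloor$ at this point. Thus $\dim S_{\le\lambda}\le(n\lambda+1)^d$. Since $\mathrm{vol}(v)>0$, we must have $d=n$. ∎

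It follows that $S^\circ$ is a Laurent polynomial ring over a finitely generated field, and that $L$ is a function field of dimension $n$.

Call $z_1,\dots,z_n\in K^*$ *adapted* if their initial forms are a $p$-basis of $L$. The monomials $\bar z^\alpha$ are then independent over $L^q$, so no cancellation occurs in an expansion $u=\sum u_\alpha^qz^\alpha$. Hence $z$ is a $0$-orthogonal $p$-basis of $K$, and $a(v)=\langle z\rangle_v$. Moreover,
$$\Phi_{\bar z,q}(\bar u)\text{ and }\partial_{\bar z}^{[\alpha]}\bar u,\text{ when nonzero, are the initial forms of }\Phi_{z,q}(u)\text{ and }\partial_z^{[\alpha]}u. \tag{4.1}$$

## 5. Bounded subalgebras of the graded ring

For an integer $M$, let $S^M\subset S$ be the subalgebra generated by $S_{\le M}$. We show that for some $M=M(n,\varepsilon)$ it is close enough to $S$ to inherit a KLT condition. The characteristic is still arbitrary. Fix
$$\delta=\tfrac16(4n+5)^{-n}.$$

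### 5.1. Elements of bounded degree

**Proposition 5.1.** *There is an integer $M=M(n,\varepsilon)$ such that:*

1. *$\liminf_{\lambda\to\infty} n!\,\lambda^{-n}\dim S^M_{\le\lambda}\ge(1-\delta)\,\mathrm{vol}(v)$, and $\operatorname{Frac}S^M=L$.*
2. *For all sufficiently large $q$ and every $0\ne h\in B$, the ideal $\psi_q(hB)$ contains an element of value at most $M+v(h)/q$.*

In (2), the lower bound on $q$ may depend on the singularity, but not on $h$.

*Proof.* Choose $z$ to consist of lifts of a basis of the value group and of a $p$-basis of the residue field. Then $z$ is adapted and $S^\circ$ is essentially étale over $k[\bar z]$. The local ring $(S_\kappa)_{\mathfrak n}$ is a localization of $S^\circ\otimes\kappa$. It is therefore regular, with parameters $\zeta_i=\bar z_i-\bar z_i(\mathfrak n)$. The initial form of every element of $K^*$ is a unit in it.

Let $\nu(\varphi)\in\mathbb N^n$ be the least exponent of $\varphi\in\kappa[[\zeta]]$ in the graded lexicographic order. The semigroup
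$$\Gamma=\{(\nu(\varphi),\lambda)\in\mathbb N^{n+1}:0\ne\varphi\in S_\kappa,\ \deg\varphi\le\lambda\}$$
generates $\mathbb Z^{n+1}$. Let $\Sigma$ be the slice of its closed cone at $\lambda=1$. By Proposition 4.3, $\Sigma\subset[0,n]^n$. By Theorem 2.3 and Proposition 4.2(1),
$$\operatorname{vol}\Sigma=\frac{\mathrm{vol}(v)}{n!}\ge\frac{\varepsilon}{n!\,(2n+2)^n}.$$
So $\Sigma$ contains a ball whose radius depends only on $n$ and $\varepsilon$. We can therefore choose $M=M(n,\varepsilon)$ so that the set
$$\Lambda=\{\alpha\in\mathbb N^n:\alpha+\mathbf 1\in\operatorname{int}(M\Sigma)\}$$
contains a translate of $\{0,e_1,\dots,e_n\}$, and its convex hull has volume at least $(1-\delta)M^n\operatorname{vol}\Sigma$.

Let $\alpha\in\Lambda$. By Theorem 2.3(1), for all large $q$ there is $b\in S_\kappa$ with $\deg b\le qM$ and $\nu(b)=q\alpha+(q-1)\mathbf 1$. Write $d\xi=j\,dz$ and put $E=J^{\lceil q/r\rceil}j^{1-q}h$. By (2.1), $\psi_q(hu)=\Phi_{z,q}(Eu)$. Set
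$$\varphi=\Phi_{\bar z,q}(\bar Eb).$$
By (4.1), $\varphi$ lies in $\operatorname{gr}_v(\psi_q(hB))\otimes\kappa$.

Since $d\bar z=d\zeta$, the operator $\Phi_{\bar z,q}$ extracts the exponents of $\zeta$ that are congruent to $(q-1)\mathbf 1$ modulo $q$. As $\bar E$ is a unit, $\nu(\varphi)=\alpha$. Using $J=j^rJ_z$ and $a(v)=\langle z\rangle_v$, we also find
$$\deg\varphi\le M+\frac{v(E)-(q-1)\sum v(z_i)}q\le M+\frac{v(h)+v(J)-(q-1)a(v)}q .$$
For large $q$ this is at most $M+v(h)/q$, which proves (2).

Taking $h=1$ shows that $\Lambda\subset\nu(S_{\le M}\otimes\kappa)$. The growth estimate in (1) follows by taking products and applying Theorem 2.3. If some homogeneous $s\in S$ were outside $\operatorname{Frac}S^M$, then $S$ would contain $S^M\oplus sS^M$. This is impossible because $2(1-\delta)>1$. ∎

### 5.2. Discrepancies over $S^M$

**Proposition 5.2.** *Let $x$ be an adapted $p$-basis contained in $B$. Let $0\ne\gamma\in B$ and $t\in\mathbb Q_{>0}$ satisfy*
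$$t\operatorname{div}\gamma\ge\tfrac1r\operatorname{div}J_x,\qquad t\,v(\gamma)-\tfrac1rv(J_x)<\tfrac14 .$$
*Then every divisorial valuation $\operatorname{ord}_F$ of $L$ that is nonnegative on $S^M$ satisfies*
$$1+\operatorname{ord}_F(d\bar x)>t\operatorname{ord}_F(\bar\gamma).$$

*Proof.* If $\operatorname{ord}_F$ vanishes on all initial forms, then $d\bar x$ is regular along $F$ and the claim is clear. Assume it does not. We will perturb $v$ in the direction of $F$ and apply Proposition 4.2.

*Step 1: the perturbation.* The restriction of $\operatorname{ord}_F$ to the residue field of $v$ is Abhyankar. Refine it to an Abhyankar valuation with residue field $k$, and compose with $v$. This gives a valuation $\mu:K^*\to\mathbb Z^n$, for some ordering of $\mathbb Z^n$, with residue field $k$. There are linear forms $\ell_0$ and $\ell_1\ne0$ with
$$v(f)=\ell_0(\mu(f)),\qquad\operatorname{ord}_F(\bar f)=\ell_1(\mu(f)).$$
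The ordering refines the lexicographic order of $(\ell_0,\ell_1)$.

By Knaf–Kuhlmann [KnKu05, Theorem 1.1], $\mu$ is centered at a smooth point of a model of $K$ on which any prescribed finite set of nonzero elements of its valuation ring consists of monomials times units. We thus obtain regular parameters $z$ with $B\subset k[[z]]$ such that the $\mu(z_i)$ form a basis of $\mathbb Z^n$. We use it as the standard basis. Then $\mu(f)$ is the least exponent of $f$, and $z$ is adapted.

For small $\tau>0$ put $\ell_\tau=\ell_0+\tau\ell_1$. There is a constant $C$ with $\ell_\tau(e_i)\ge(1-C\tau)\ell_0(e_i)$. So the monomial valuation $w_\tau$ with weights $\ell_\tau(e_i)$ satisfies $w_\tau\ge(1-C\tau)v$ on $B$.

Let $\mu_\tau(f)$ be the exponent of $f$ minimizing $\ell_\tau$, with ties broken by the given ordering. For each fixed $f$, Dickson's lemma shows that $\mu_\tau(f)=\mu(f)$ for small $\tau$. Terms $c^pz^\alpha$ with different $\alpha\in[0,p)^n$ have different values under $\mu_\tau$, so $z$ is $0$-orthogonal for $w_\tau$. Put $\rho=\mathbf 1-\mu(J_z)/r$. For small $\tau$, Lemma 3.3(1) gives
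$$a(w_\tau)=\ell_\tau(\rho)=a(v)+\tau\ell_1(\rho).$$

*Step 2: comparison of convex bodies.* Let $\Sigma_\tau$ be the part of the closed cone of $\mu_\tau(B\setminus0)$ on which $\ell_\tau\le1$. By Theorem 2.3, for small $\tau$,
$$\operatorname{vol}\Sigma_\tau=\mathrm{vol}(w_\tau)/n!\le(1+\delta)\,\mathrm{vol}(v)/n!.$$
By Proposition 5.1(1) and Theorem 2.3, there are finitely many $f_i\in\mathfrak m$ with $\bar f_i\in S^M$ such that
$$\Pi_\tau=\operatorname{conv}\{0,\ \mu(f_i)/\ell_\tau(\mu(f_i))\}$$
has volume greater than $(1-2\delta)\,\mathrm{vol}(v)/n!$ at $\tau=0$. For small $\tau$ we then have $\Pi_\tau\subset\Sigma_\tau$ and $\operatorname{vol}(\Sigma_\tau\setminus\Pi_\tau)\le6\delta\operatorname{vol}\Pi_\tau$.

Since $\operatorname{ord}_F\ge0$ on $S^M$, we have $\ell_1(\Pi_\tau)=[0,T_\tau]$, where $T_\tau\to T=T_0>0$. Suppose a point of $\Sigma_\tau$ has $\ell_1=-sT_\tau$ or $\ell_1=(1+s)T_\tau$, with $s>0$. Shrink $\Pi_\tau$ towards this point with ratio $s/(1+s)$. The image lies in $\Sigma_\tau\setminus\operatorname{int}\Pi_\tau$, so $(s/(1+s))^n\le6\delta$. This means $s\le s_0:=1/(4n+4)$. Thus
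$$-s_0T_\tau\le\ell_1\le2T_\tau\quad\text{on }\Sigma_\tau. \tag{5.1}$$

*Step 3: differentiation.* Let $0\ne f\in\mathfrak m$ and $u=\mu_\tau(f)$. By (5.1),
$$v(f)\le\ell_0(u)=\ell_\tau(u)-\tau\ell_1(u)\le(1+\tau s_0T_\tau)\,w_\tau(f).$$
Apply Proposition 4.2(2) to $w=(1+\tau s_0T_\tau)w_\tau$, and evaluate at an $f_i$ for which $T$ is attained. We get
$$1+\tau T\le\exp\big(\tau s_0T\,a(v)+\tau\ell_1(\rho)+o(\tau)\big).$$
Since $s_0a(v)\le1/2$, it follows that $\ell_1(\rho)\ge T/2$.

Write $dx=j\,dz/(z_1\cdots z_n)$, so that $\mu(j)=\rho+\mu(J_x)/r$. Both bases are adapted, so $d\bar x=\bar j\,d\bar z/(\bar z_1\cdots\bar z_n)$. A wedge of logarithmic differentials has at most a simple pole. Hence
$$1+\operatorname{ord}_F(d\bar x)\ge\operatorname{ord}_F(\bar j)\ge T/2+\tfrac1r\operatorname{ord}_F(\bar J_x).$$
For sufficiently divisible $m$, the element $h=\gamma^{tm}/J_x^{m/r}$ lies in $B$ and has $v(h)<m/4$. By (5.1), $\operatorname{ord}_F(\bar h)\le2Tv(h)<mT/2$. Combining the last two inequalities proves the proposition. ∎

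## 6. Frobenius splittings in large characteristic

### 6.1. Hara's theorem in a bounded family

The size of $p$ enters only through the next proposition. We use the following theorem of Takagi [Tak04, Theorem 3.2], which builds on [Har98b] and [MS97]. Let $Z$ be a normal variety in characteristic zero, and let $\Theta\ge0$ be a $\mathbb Q$-divisor with $K_Z+\Theta$ $\mathbb Q$-Cartier. Then the multiplier ideal $\mathcal J(Z,\Theta)$ reduces to the test ideal on all closed fibres over a dense open subset of the base of a model.

**Proposition 6.1.** *Fix integers $n<d$ and $t\in\mathbb Q_{>0}$. The following holds if $p$ is large in terms of $n,d,t$.*

*Let $S'$ be an $\mathbb R$-graded $k$-domain generated by homogeneous elements $s_1,\dots,s_d$, such that $\operatorname{Spec}S'\subset\mathbb A^d$ has degree at most $d$. Assume that $s=(s_1,\dots,s_n)$ is a $p$-basis of $\operatorname{Frac}S'$ and that $s_d\ne0$. Assume also that*
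$$1+\operatorname{ord}_F(ds)>t\operatorname{ord}_F(s_d)$$
*for every divisorial valuation $\operatorname{ord}_F$ that is nonnegative on $S'$.*

*Then for every nonzero homogeneous $c\in S'$, there are arbitrarily large $q$ and homogeneous $f\in S'$ such that $\Phi_{s,q}(fc\,s_d^{\lceil tq\rceil})$ is nonzero of degree zero.*

*Proof.* Subvarieties of $\mathbb A^d$ of degree at most $d$, in all characteristics, are geometric fibres of one family of finite type over $\mathbb Z$ [Kle71]. By Noetherian induction it suffices to treat a dense open subset of an integral base $\operatorname{Spec}A$. Bases of positive characteristic are excluded by taking $p$ large. We may assume that the generic fibre is geometrically integral of dimension $n$, with $ds\ne0$ and $s_d\ne0$. Otherwise no fibre over some dense open subset satisfies the hypotheses.

Let $Z$ be the normalization of the generic fibre. Choose a nonzero regular function $c_0$ on $Z$ with $\operatorname{div}c_0\ge\operatorname{div}(ds)$, and put
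$$K_Z=\operatorname{div}(ds/c_0),\qquad\Theta=t\operatorname{div}s_d-K_Z\ge0.$$
Take a resolution on which $\operatorname{div}(ds)$ and $\operatorname{div}s_d$ are supported on one simple normal crossings divisor. After a finite extension and a localization of $A$, these data spread out. We may assume that the components of the divisor are geometrically integral, and that the orders of $ds$ and $s_d$ along them are the same on all fibres.

If one fibre satisfies the hypothesis, the same inequalities hold on the resolution of $Z$. They say that $c_0\in\mathcal J(Z,\Theta)$. After localizing $A$ again, $c_0$ lies in the test ideal of every closed fibre.

Work on such a fibre. The maps defining the test ideal are $u\mapsto c_0\Phi_{s,q}(bu/c_0)$ with $\operatorname{div}b\ge t(q-1)\operatorname{div}s_d$. For any $q_0$ and any nonzero regular $c'$, the test ideal is contained in the sum of the images of $c'$ under those maps with $q\ge q_0$. Take $c'$ to be the product of $c\,c_0\,s_d^{\lceil t\rceil+2}$ and a nonzero element of the conductor. We obtain
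$$1\in\sum_{q\ge q_0}\Phi_{s,q}\big(c\,s_d^{\lceil tq\rceil}S'\big) \tag{6.1}$$
for every closed geometric fibre $\operatorname{Spec}S'$ and every $0\ne c\in S'$.

Now let $S'$ be a graded fibre at an arbitrary point $A\to k$. Choose a finitely generated subring $A'\subset k$ containing the image of $A$, over which $c$ and homogeneous equations for $S'$ are defined. Specialize to a general closed point of $\operatorname{Spec}A'$. By (6.1), there are $q\ge q_0$ and a monomial $f$ in the $s_i$ for which the conclusion holds on that fibre.

The degree condition is numerical, so it holds over $k$ as well. By (2.3), nonvanishing means $\partial_s^{[(q-1)\mathbf 1]}(fc\,s_d^{\lceil tq\rceil})\ne0$. This Hasse derivative is a regular function on the locus where the family is étale over $\mathbb A^n_{A'}$, and it commutes with base change. It is nonzero on a closed fibre, so it is nonzero on the generic fibre. ∎

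### 6.2. Proof of Theorem 1.2

*Idea of the proof.* We first bound the boundary by a small multiple of the divisor of an element $g$ of bounded value. This removes the dependence on the index $r$. We then replace an arbitrary element $u$ with $v(u)\le q/24n$ by an element $H$ of bounded value. Propositions 5.2 and 6.1 give a splitting along $g$ and $H$. Integration by parts turns it into a splitting along $u$.

**Step 1: Bounding the boundary.** Let $M$ be as in Proposition 5.1. Since $\operatorname{Frac}S^M=L$, there is an adapted $p$-basis $x$ in $B$ with $v(x_i)\le M$. Put
$$D=\operatorname{div}(dx)+\Delta=\tfrac1r\operatorname{div}J_x,\qquad d_0=\tfrac1rv(J_x)=\sum_i v(x_i)-a(v)\le nM.$$
All nonzero coefficients of $D$ are at least $\varepsilon$. Set $i=\lceil1/\varepsilon\rceil$ and $l=16(M+1+inM)$.

Apply Proposition 5.1(2) to $h=J_x^{\lceil(l+i)q/r\rceil}$, with $q$ large. We obtain $0\ne g\in B$ with
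$$\operatorname{div}g\ge\lfloor(l+i)D\rfloor\ge lD,\qquad v(g)\le M+1+(l+i)d_0\le l\big(d_0+\tfrac1{16}\big).$$
In particular $v(g)$ is bounded in terms of $n$ and $\varepsilon$. Choose a multiple $m$ of $2l$, depending only on $n$ and $\varepsilon$, such that
$$(6n^2+2n+1)\,v(g)+3nM<m/16. \tag{6.2}$$

**Main Claim.** *If $p$ is large in terms of $n$ and $\varepsilon$, then for all $q\ge m$ and all $u\in B$ with $v(u)\le q/24n$, we have $u\notin I_q$.*

**Step 2: Replacing $u$ by an element of bounded value.** Fix such $q$ and $u$. Take $q_1\ge q$ large, and put $u_1=u^{q_1/q}$. By Proposition 5.1(2), there is $h\in\psi_{q_1}(u_1^mB)$ with
$$v(h)\le M+m/24n.$$
By (2.1) we can write $h=\Phi_{x,q_1}(bu_1^m)$ with $\operatorname{div}b\ge(q_1-1)\operatorname{div}(dx)$. In particular $b\in B$. Put $H=g^{2n}h$.

By Lemma 2.2, the operators $\mathcal D_\alpha=g^{2|\alpha|}\partial_x^{[\alpha]}$ preserve $B$. They satisfy the Leibniz rule. Let
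$$\mathfrak c=\big(\mathcal D_\alpha u_1:|\alpha|\le2nq_1/m\big)\subset R.$$
By (2.3), $g^{2n(q_1-1)}h^{q_1}=\mathcal D_{(q_1-1)\mathbf 1}(bu_1^m)$. In each term of the Leibniz expansion, at least $m/2$ of the factors $u_1$ are differentiated to order at most $2nq_1/m$. Hence $H^{q_1}\in\mathfrak c^{m/2}$, so $H^{\lceil2q_1/m\rceil}$ is integral over $\mathfrak c$.

The ideal $\mathfrak c$ has a reduction with at most $n$ generators. By the Briançon–Skoda theorem [HH90, Theorem 5.4], the integral closure of $\mathfrak c^n$ lies in the tight closure of $\mathfrak c$. Note that $n\lceil2q_1/m\rceil\le3nq_1/m$. So there is $0\ne c\in B$ such that, for all large $q_2$ and with $u_2=u^{q_2/q}$,
$$c\,H^{3n\lceil q_2/m\rceil}\in\mathfrak c^{[q_2/q_1]}\subset\big(\mathcal D_\alpha u_2:|\alpha|\le2nq_2/m\big). \tag{6.3}$$
The last inclusion uses (2.3). Since $\operatorname{Frac}S^M=L$, we may replace $c$ by a multiple and assume $\bar c\in S^M$.

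**Step 3: Applying Hara's theorem.** Put
$$\gamma=g^{m/l+2n+1}H^{3n},\qquad t=1/m.$$
Then $t\operatorname{div}\gamma\ge D$. By Steps 1 and 2 and by (6.2),
$$t\,v(\gamma)-d_0<\tfrac1{16}+\tfrac18+\tfrac1{16}=\tfrac14 .$$
Thus Proposition 5.2 applies. Moreover $v(\gamma)\le M':=m(nM+1)$.

Let $S'=S^{M'}$. Use as generators the $\bar x_i$, a homogeneous basis of $S_{\le M'}$, and $\bar\gamma$. Polynomials of degree at most $j$ in these generators lie in $S_{\le jM'}$. By Corollary 4.4, the number of generators and the degree of $\operatorname{Spec}S'$ are therefore bounded by some $d=d(n,\varepsilon)$. We repeat generators if necessary to have exactly $d$ of them.

Let $p_0$ be the bound from Proposition 6.1 for $n$, $d$ and $t$. It depends only on $n$ and $\varepsilon$. For $p>p_0$, that proposition and (4.1) give arbitrarily large $q_2$ and $f\in B$ with
$$v\big(\Phi_{x,q_2}(fc\,\gamma^{\lceil q_2/m\rceil})\big)=0. \tag{6.4}$$

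**Step 4: Proof of the Main Claim.** Put $j=(m/l+2n+1)\lceil q_2/m\rceil$. By (6.3), the element in (6.4) is a sum of terms
$$\Phi_{x,q_2}(b_\alpha g^j\mathcal D_\alpha u_2),\qquad b_\alpha\in R,\quad|\alpha|\le2nq_2/m<q_2.$$
Each term lies in $R$ by (2.2), so one of them is a unit. By (2.3) it equals $\pm\Phi_{x,q_2}(b'u_2)$, where $b'=\partial_x^{[\alpha]}(b_\alpha g^{j+2|\alpha|})$. By Lemma 2.2 and the inequality $q\ge m$, on $\operatorname{Spec}R$ we have
$$\operatorname{div}b'\ge(j-|\alpha|)\operatorname{div}g\ge\Big(\frac{q_2}l+\frac{q_2}m\Big)\operatorname{div}g\ge q_2D+\frac{q_2}q\operatorname{div}g .$$

Since $g$ vanishes on $\operatorname{Supp}\Delta$, we have $\lceil(q-1)\Delta\rceil\le q\Delta+\operatorname{div}g$. Write $q=p^e$. By (2.2), the formula
$$y\longmapsto\Phi_{x,q_2}\big(b'\,y^{q_2/q}\big)$$
defines an $R$-linear map $F^e_*R(\lceil(q-1)\Delta\rceil)\to R$. It sends $u$ to a unit, so $u\notin I_q$.

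**Step 5: Completion of the proof.** The Main Claim gives $I_q\subset\mathfrak a_{q/24n}(v)R$ for all $q\ge m$. By Proposition 4.2(1),
$$s(R,\Delta)\ge\frac{\mathrm{vol}(v)}{n!\,(24n)^n}\ge\frac{\widehat{\mathrm{vol}}}{n!\,(48n(n+1))^n}>0 .$$
In particular $(R,\Delta)$ is strongly $F$-regular.

For the upper bound, work over the original field. Let $E$ be a divisor with center $o$, and let $z$ be a $0$-orthogonal $p$-basis for $\operatorname{ord}_E$. Every map in the definition of $I_q$ is $\Phi_{z,q}(b\,\cdot)$ for some $b$ with $b^r/J_z^{q-1}\in R$. It sends $u$ to an element of order at least $(\operatorname{ord}_Eu-(q-1)A(E))/q$. Hence $\mathfrak a_{qA(E)}(\operatorname{ord}_E)\subset I_q$. This gives $s(R,\Delta)\le A(E)^n\,\mathrm{vol}(\operatorname{ord}_E)/n!$, and we take the infimum over $E$. ∎

### 6.3. Consequences and examples

*Proof of Corollary 1.3.* We have $s(R)\ge s(R,\Delta)\ge1/C$, so $R$ is strongly $F$-regular. It is therefore Cohen–Macaulay and pseudo-rational [HH90], [Smi97].

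Luo and Polstra [LuoP26] show that a strongly $F$-regular local ring of dimension $n$ has multiplicity at most $n!/s(R)^{n-1}$. Abhyankar's inequality for Cohen–Macaulay rings then bounds the embedding dimension. Finally, $1/s(R)$ bounds the order of each torsion divisor class [CR22] and the order of the local étale fundamental group [CRST18]. ∎

**Remark 6.2.** The volume hypothesis is necessary: in every characteristic there are canonical threefold singularities that are not $F$-pure [CTW18].

The hypothesis on the coefficients is also necessary. On $\mathbb A^n$ take $f=\sum x_i^{p+1}$ and $\Delta=\frac1p\operatorname{div}f$. Blowing up the origin shows that $\operatorname{lct}(f)\ge2/(p+1)$. So $A_{\mathbb A^n,\Delta}\ge\frac14A_{\mathbb A^n}$. Izumi's inequality $\operatorname{ord}_E\le A_{\mathbb A^n}(E)\operatorname{ord}_0$ then gives $\widehat{\mathrm{vol}}\ge4^{-n}$. But $f\in\mathfrak m^{[p]}$, so the pair is not strongly $F$-regular.

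**Remark 6.3.** The general reductions of a fixed complex KLT pair satisfy the hypotheses of Theorem 1.2 with a single $\varepsilon$. To see this, spread out $\xi$, $J$ and a log resolution of $(X,\Delta+\operatorname{div}J)$. There is then a constant $C$, independent of the reduction, with
$$1+\operatorname{ord}_E(d\xi)=A(E)+\tfrac1r\operatorname{ord}_E(J)\le C\,A(E).$$
The left side bounds the log discrepancy over $\mathbb A^n$ of the restriction of $\operatorname{ord}_E$ to $k(\xi)$. Izumi's inequality on $k[\xi]$ gives $\mathrm{vol}(\operatorname{ord}_E)\ge(C\,A(E))^{-n}$. Hence the reductions have normalized volume at least $C^{-n}$, and Theorem 1.2 gives uniform positivity of their $F$-signatures.

The normalized volume of a reduction is also at least its Frobenius volume, which tends to the complex normalized volume by [TT26, Theorem A]. So the lower bound in Theorem 1.2 is linear in the complex normalized volume in the limit.
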